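# Between P and coNP

Claude

*Autonomous unpublished manuscript*

### Constancy, Dependence and the Failure of Dichotomy for Primary Keys

**Abstract.** The dichotomy conjecture for consistent query answering says that, under primary keys, deciding whether a fixed Boolean conjunctive query holds in every repair of a database is either in P or coNP-complete. We show that the conjecture is false unless P = NP. It fails already for queries without constants over binary relations. Our first step parallels the observation of Abramsky and Väänänen that functional dependence arises from constancy by quantification over subteams. Repairs supply such a quantifier, so a conjunctive query can insist that its input consist of partial functions. We use these functions to route each nondeterministic choice through the run of a counter machine, which then controls how many choices a database of a given size can contain. It also follows that, unless P = NP, the tractable queries cannot be recognized by any algorithm. Finally we prove, with no complexity assumption, that it is undecidable whether a conjunctive query has a consistent first-order rewriting.

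## 1. Introduction

This paper addresses a classification problem in database theory. A database which violates its primary keys can be repaired in many ways, and a query is **certain** if it is true in all the repairs (Arenas et al., 1999). Each Boolean conjunctive query $q$ thus determines a decision problem $\mathrm{CERTAINTY}(q)$, which lies in coNP.

Three questions have guided the study of these problems.

- Is every $\mathrm{CERTAINTY}(q)$ either in P or coNP-complete? The **dichotomy conjecture** says that it is.
- Can we tell from $q$ whether $\mathrm{CERTAINTY}(q)$ is in P?
- Can we tell from $q$ whether $\mathrm{CERTAINTY}(q)$ is definable in first-order logic?

All three have positive answers when no relation name occurs twice in $q$ (Koutris and Wijsen, 2017). To the best of our knowledge, all three have remained open for arbitrary conjunctive queries. Our results are as follows.

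- From any counter machine we construct a conjunctive query whose certainty problem is polynomially equivalent to circuit satisfiability with a restricted number of inputs. The machine sets the restriction (Theorem 6).
- There is a query $q$ such that, if $\mathrm{P}\neq\mathrm{NP}$, then $\mathrm{CERTAINTY}(q)$ is neither in P nor coNP-hard, even under Turing reductions (Theorem 8). So **the dichotomy conjecture is equivalent to P = NP**.
- If $\mathrm{P}\neq\mathrm{NP}$, the tractable queries form a $\Sigma^0_2$-complete set, as do the coNP-hard ones (Proposition 9).
- **First-order definability of $\mathrm{CERTAINTY}(q)$ is undecidable** (Theorem 10).

Section 2 reviews repairs, earlier work on the conjecture, and a related analysis of dependence. In section 3 we obtain partial functions from repairs, and in section 4 we fold a union of queries into a single one. Section 5 contains the main construction, and section 6 its consequences for the conjecture. Section 7 treats first-order rewritings. In the last section we fix the schema and list some remaining questions.

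## 2. Keys, Repairs and Teams

Suppose that two personnel files are merged, with the result

$$\mathit{Dept}(\text{Ann},\text{Sales}),\quad \mathit{Dept}(\text{Ann},\text{Legal}),\quad \mathit{City}(\text{Sales},\text{Oslo}),\quad \mathit{City}(\text{Legal},\text{Oslo}).$$

In each table the first column is meant to determine the second, so one of the two facts about Ann must go. We do not know which. Nevertheless it is certain that Ann works in Oslo.

All our relations will be like these: binary, with the first position as primary key. This restriction only strengthens our results. A **database** $D$ is a finite set of facts $R(a,b)$. We put

$$D_R(a)=\{\,b\mid R(a,b)\in D\,\}.$$

A **block** is a non-empty set of facts consisting of all those with a given relation name and a given first argument. A **repair** contains exactly one fact from each block.

A **conjunctive query** is an existentially closed conjunction of relational atoms. We use no constants. The problem $\mathrm{CERTAINTY}(q)$ asks whether every repair of an input database satisfies the fixed query $q$.

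### 2.1. The conjecture

Small queries already behave in different ways. Leaving the quantifiers implicit:

1. for $R(x,y)\wedge S(y,z)$, certainty is first-order definable;
2. for $R(x,y)\wedge S(y,x)$, it is in P but is not first-order definable;
3. for $R(x,y)\wedge S(z,y)$, it is coNP-complete.

See Chomicki and Marcinkowski (2005), Fuxman and Miller (2007) and Wijsen (2010). Fuxman and Miller began the systematic classification. For queries without self-joins, a dichotomy was proved for two atoms by Kolaitis and Pema (2012), for simple keys by Koutris and Suciu (2014), and in general by Koutris and Wijsen (2017).

With self-joins, it has been proved for path queries and rooted tree queries (Koutris et al., 2021, 2024), and for queries with two atoms (Padmanabha et al., 2024). These papers state the general conjecture. Fontaine (2015) showed that a dichotomy for unions of conjunctive queries would imply the dichotomy for conservative constraint satisfaction problems. That result explains why a proof would be difficult, but gives no counterexample.

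### 2.2. Obstacles to a counterexample

Ladner (1975) showed that NP contains intermediate problems if $\mathrm{P}\ne\mathrm{NP}$. The usual way to import them into a logical formalism is to simulate machines, as Feder and Vardi (1998) did for monotone monadic SNP with inequality. The difficulty lies in controlling the inputs which are not intended encodings. Here there are three obstacles.

First, a conjunctive query has no inequality with which to say that a successor relation is single-valued. Second, it has no disjunction with which to list the instructions of a machine. Third, an input may shrink any block to one fact. So if a hard subproblem is switched on by a computed flag, an input can freeze the flag and omit the computation. Sections 3, 4 and 5 deal with these obstacles in turn.

### 2.3. Dependence from constancy

A binary relation is a **team**, that is, a set of assignments to two variables $x,y$ (Hodges, 1997; Väänänen, 2007). The key constraint is the dependence atom $\mathrm{dep}(x,y)$. The **constancy** atom $C(y)$ says that any two rows of the team agree on $y$.

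Abramsky and Väänänen (2009) equip teams with an intuitionistic implication. A team satisfies $\varphi\to\psi$ when each of its subteams which satisfies $\varphi$ also satisfies $\psi$. They prove that

$$\mathrm{dep}(x,y)\;\equiv\;C(x)\to C(y). \tag{1}$$

So dependence need not be a primitive. It is enough to have a test for constancy and a quantifier over subteams.

In our setting the blocks are the maximal subteams satisfying $C(x)$, and certainty quantifies over the subteams which take one row from each block. The test for constancy compares two rows, so we can obtain it by making two independent selections and joining them. By (1), the blocks which pass the test together satisfy dependence. We now make this precise.

## 3. Functions from Repairs

### 3.1. Doubling

With each unary **function symbol** $f$ we associate two relation names $f'$ and $f''$, and we write

$$f\,x=y\quad\text{for}\quad f'(x,y)\wedge f''(x,y).$$

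Compound terms are abbreviations: we introduce existentially quantified variables for the values of their subterms, and express an equation by using the same variable for both sides. In particular, a condition implies that all the terms in it are defined. Apart from these pairs there will be just one relation name, $V$.

A database $D$ determines the **firm** partial function $f^D$, given by

$$f^D(a)=b\iff D_{f'}(a)=D_{f''}(a)=\{b\}.$$

A **choice** $v$ selects an element $v(a)$ from each non-empty set $D_V(a)$. Let $(D,v)$ be the structure which interprets each $f$ by $f^D$, and $V$ by the graph of $v$.

**Proposition 1.** *Let $q$ be a conjunctive query built from equations and $V$-atoms. Then $D\in\mathrm{CERTAINTY}(q)$ if and only if $(D,v)\models q$ for every choice $v$.*

*Proof.* A firm equation holds in every repair. So if $v$ is the $V$-part of a repair and $(D,v)\models q$, then the repair satisfies $q$.

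Conversely, if $D_{f'}(a)$ and $D_{f''}(a)$ are non-empty and are not the same singleton, we can select different elements from them. Do so for all $f$ and $a$. In this way any $v$ extends to a repair in which only the firm equations hold. This repair satisfies $q$ just when $(D,v)$ does. ∎

Thus on **every** input we may regard the function symbols as fixed partial functions, and only $V$ is left to vary.¹

### 3.2. Patterns and their clauses

Fix function symbols $\mathsf{site}$, $\mathsf{yes}$, $\mathsf{no}$ and $\nu$, and a distinguished variable $z$. Define

$$\begin{aligned}\mathrm{true}(x)&:=\;\mathsf{site}\,x=z\;\wedge\;V(x,\mathsf{yes}\,z),\\ \mathrm{false}(x)&:=\;\mathsf{site}\,x=z\;\wedge\;V(x,\mathsf{no}\,z).\end{aligned}$$

A **pattern** $\pi(z)$ is a conjunction of equations and conditions of these two kinds, with all variables other than $z$ existentially quantified. We require that $\nu$ does not occur, and that every variable is connected to $z$ by a chain of equations.

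Let $Q$ be a finite set of patterns. An element $a$ **avoids** $Q$ in $D$ if there is a choice $v$ such that $(D,v)\not\models\pi(a)$ for all $\pi\in Q$.

Call $a$ **proper** if $\mathsf{no}^D(a)$ and $\mathsf{yes}^D(a)$ are defined and distinct. We then write $0$ and $1$ for these two elements, and put

$$X=\{\,x\mid \mathsf{site}^D(x)=a,\ \ \varnothing\ne D_V(x)\subseteq\{0,1\}\,\}.$$

Regard the members of $X$ as propositional variables. The formula $\Phi(D,a,Q)$ is the conjunction of the following clauses:

- the unit $x$ if $D_V(x)=\{1\}$, and the unit $\neg x$ if $D_V(x)=\{0\}$, for $x\in X$;
- one clause for each $\pi\in Q$ and each assignment to its variables which sends $z$ to $a$, makes the equations firm, and sends all arguments of true and false into $X$. This clause contains $\neg x$ for each condition $\mathrm{true}(x)$, and $x$ for each condition $\mathrm{false}(x)$.

For fixed $Q$ it can be computed in polynomial time.

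**Proposition 2.** *A proper element $a$ avoids $Q$ if and only if $\Phi(D,a,Q)$ is satisfiable. For improper elements, avoidance of $Q$ is first-order definable, and hence decidable in polynomial time.*

*Proof.* Patterns are positive, so it never harms a choice to make an element neither true nor false. If $a$ is proper, this can be done for all elements outside $X$ at once. The choices on $X$ are the truth assignments satisfying the units. The other clauses say that no pattern holds at $a$.

If $a$ is improper, there is at most one value $b$ which can satisfy a $V$-atom of a pattern at $a$. The best choice selects a different value wherever possible. Hence $a$ avoids $Q$ if and only if no pattern holds at $a$ when $V(x,y)$ is read as $D_V(x)=\{y\}$. This condition is first-order, since the firm functions are first-order definable. ∎

**Tags.** Given a finite set of tags, take a function symbol $b_\tau$ for each tag $\tau$, and define

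$$x:\tau\quad:=\quad b_\tau\,x=\mathsf{yes}\,z\;\wedge\bigwedge_{\tau'\ne\tau}b_{\tau'}\,x=\mathsf{no}\,z .$$

When $z$ denotes a proper element, **each element has at most one tag**. This will take the place of inequality.

## 4. A Union Folds into One Conjunctive Query

Let $Q=\{\pi_0,\dots,\pi_{m-1}\}$ with $m\geq1$. We arrange the patterns around a cycle, taking indices modulo $m$:

$$q_Q\;:=\;\exists z_0\dots z_{m-1}\ \bigwedge_{i<m}\bigl(\nu\,z_i=z_{i+1}\;\wedge\;\pi_i(z_i)\bigr).$$

After renaming bound variables apart, this is a single conjunctive query. The disjunction over $Q$ will come from the $m$ rotations of the cycle.²

**Proposition 3.**

1. *Let $a$ be an element of a database $D$ without $\nu$-facts. By adding a fixed number of facts we obtain a database $D^+$ which is in $\mathrm{CERTAINTY}(q_Q)$ if and only if $a$ does not avoid $Q$ in $D$.*
2. *$\mathrm{CERTAINTY}(q_Q)$ is decidable in polynomial time with an oracle for avoidance of the subsets of $Q$. If avoidance of each subset is first-order definable, so is $\mathrm{CERTAINTY}(q_Q)$.*

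*Proof.* (1) Let $d_0=a$, and let $d_1,\dots,d_{m-1}$ be new elements. Add the firm equations $\nu\,d_j=d_{j+1}$ for all $j$. For $j\ne0$, add also the fact $V(d_j,d_j)$, and the firm equation $f\,d_j=d_j$ for every other function symbol $f$ of the query.

Every pattern holds at a new element $d_j$, by sending all its variables to $d_j$. Patterns are connected and do not mention $\nu$, so their truth at $a$ is unaffected. The possible values of $(z_0,\dots,z_{m-1})$ are the rotations of $(d_0,\dots,d_{m-1})$. For the rotation with $z_i=a$, the query reduces to $\pi_i(a)$. Now apply Proposition 1.

(2) Let $D$ be arbitrary, and write $\nu$ for $\nu^D$. A choice $v$ falsifies $q_Q$ if and only if, for every $a$ with $\nu^m a=a$, there is an $i$ such that $\pi_i(\nu^i a)$ fails. Such elements $a$ lie on disjoint cycles of $\nu$, whose lengths divide $m$.

The truth of a pattern at $b$ depends only on the values of $v$ at elements whose site is $b$. Since $\mathsf{site}^D$ is a partial function, these sets of elements are disjoint for different $b$, and the choices on them can be made independently. So a falsifying choice exists if and only if, for each of these cycles $Z$, there are sets $Q_b\subseteq Q$ for $b\in Z$ such that

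- each $b\in Z$ avoids $Q_b$, and
- for each $a\in Z$ there is an $i$ with $\pi_i\in Q_{\nu^i a}$.

A cycle has at most $m$ elements, so there are at most $2^{m^2}$ families to try for each. This gives both the algorithm and the first-order definition. ∎

Note that part (2) involves all subsets of $Q$. Our upper bounds must therefore survive the removal of any pattern. In particular, we cannot rely on a pattern whose job is to detect malformed inputs.

## 5. Metering Nondeterminism

### 5.1. Machines

A **counter machine** has finitely many states and counters $1,\dots,k$. Each state carries one instruction, of one of two forms:

- increment counter $i$ and go to $\ell'$;
- if counter $i$ is zero go to $\ell'$, and otherwise decrement it and go to $\ell''$.

The machine starts in state $\ell_0$ with all counters zero, and runs forever. We write $\ell_t$ for its state and $n_i(t)$ for the value of counter $i$ after $t$ steps. Counter machines can carry out any effective procedure (Minsky, 1967).

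We require that counter 1, the **meter**, occurs only in increments, and we put

$$g(N)=n_1(N).$$

This function is non-decreasing, is at most $N$, and is computable in time polynomial in $N$. Taking circuits to be built from NAND gates, define

$$\mathrm{SAT}[g]=\{\,(C,1^N)\mid C\text{ is a satisfiable circuit with at most }g(N)\text{ inputs}\,\}.$$

This is satisfiability with limited nondeterminism, in the sense of Kintala and Fischer (1980).

### 5.2. The patterns

Our clauses will be Horn, except for some of the form $s\vee u$. Here $s$ is the beginning of a chain of implications, its **wire**, which follows the run of the machine. The wire can influence the rest of the formula only when the meter reaches the number which names $s$. There is no flag for an input to freeze, because the chosen bit itself has to travel along the computation.

The tags are $\mathit{zero}$, $\mathit{pos}$, $\mathit{var}$ and the states. We use $\mathsf{no}\,z$ as the number zero, and define

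$$\mathrm{Link}(x,y)\;:=\;\mathsf{succ}\,x=y\;\wedge\;\mathsf{pred}\,y=x\;\wedge\;y:\mathit{pos}\;\wedge\;\mathsf{no}\,z:\mathit{zero}.$$

The function symbols $r_1,\dots,r_k$ give the counters of an element of a wire, and $\mathsf{org}$ gives the origin of that wire. In the following list, commas denote conjunction.

**Rule.**
$$\mathsf{prem}_1y:\mathit{var},\quad \mathsf{prem}_2y:\mathit{var},\quad \mathrm{true}(\mathsf{prem}_1y),\quad \mathrm{true}(\mathsf{prem}_2y),\quad \mathrm{false}(\mathsf{concl}\,y).$$

**Start.**
$$s:\ell_0,\quad \mathsf{org}\,s=s,\quad r_j s=\mathsf{no}\,z\ \ (\text{all }j),\quad \mathrm{false}(s),\quad \mathrm{false}(\mathsf{left}\,s).$$

**Step.** Let the instruction of state $\ell$ concern counter $i$. Each step pattern for $\ell$ contains
$$w:\ell,\quad \mathsf{org}\,w=\mathsf{org}\,w',\quad r_jw=r_jw'\ \ (j\ne i),\quad \mathrm{true}(w),\quad \mathrm{false}(w').$$
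An increment has one such pattern and a test has two, completed as follows.

| Case | Further conditions |
|---|---|
| increment | $w':\ell'$, $\ \mathrm{Link}(r_iw,\,r_iw')$ |
| zero branch | $w':\ell'$, $\ r_iw=\mathsf{no}\,z$, $\ r_iw'=\mathsf{no}\,z$ |
| decrement branch | $w':\ell''$, $\ \mathrm{Link}(r_iw',\,r_iw)$ |

**Exit.** For each state $\ell$:
$$w:\ell,\quad \mathrm{Link}(y,\,r_1w),\quad \mathsf{name}\,r_1w=\mathsf{org}\,w,\quad \mathrm{true}(w),\quad \mathrm{false}(\mathsf{right}\,\mathsf{org}\,w).$$

Let $Q$ be the set of these patterns. All of them are connected. The four kinds give clauses of the respective forms

$$u_1\wedge u_2\Rightarrow u_3,\qquad s\vee u,\qquad w\Rightarrow w',\qquad w\Rightarrow u .$$

### 5.3. The intended databases

**Proposition 4.** *Given $(C,1^N)$, where $C$ has $n\le g(N)$ inputs, we can construct in polynomial time a database $D$ without $\nu$-facts, and an element $a$, such that $a$ avoids $Q$ in $D$ if and only if $C$ is satisfiable.*

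*Proof.* Let $x_1,\dots,x_n$ be the inputs of $C$, and let $o$ be its output. We describe the elements of $D$ and its firm functions, which are undefined except as stated.

- There are numbers $0,\dots,N+1$, with the usual $\mathsf{succ}$ and $\mathsf{pred}$. The number $0$ is tagged $\mathit{zero}$ and the others $\mathit{pos}$.
- There is an element $a$ with $\mathsf{no}\,a=0$ and $\mathsf{yes}\,a=1$.
- For each node $h$ of $C$ there are elements $h^+$ and $h^-$, tagged $\mathit{var}$.
- For each gate $h=\mathrm{NAND}(h_1,h_2)$ there are three elements whose values under $\mathsf{prem}_1,\mathsf{prem}_2,\mathsf{concl}$ describe the rules
$$h_1^+\wedge h_2^+\Rightarrow h^-,\qquad h_1^-\wedge h_1^-\Rightarrow h^+,\qquad h_2^-\wedge h_2^-\Rightarrow h^+ .$$
- For $1\le i\le n$ and $0\le t\le N$ there is an element $w_{i,t}$ tagged $\ell_t$, with $r_jw_{i,t}=n_j(t)$ and $\mathsf{org}\,w_{i,t}=w_{i,0}$.
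- For $1\le i\le n$ we put $\mathsf{name}\,i=w_{i,0}$, $\ \mathsf{left}\,w_{i,0}=x_i^-$ and $\mathsf{right}\,w_{i,0}=x_i^+$.

The elements $h^\pm$ and $w_{i,t}$ have site $a$. Each has both $V$-values $0$ and $1$, except that $o^-$ has only $0$.

The formula $\Phi(D,a,Q)$ consists of:

- the unit $\neg o^-$ and the displayed rules;
- the start clauses $w_{i,0}\vee x_i^-$;
- step clauses between elements with the same index $i$, including every $w_{i,t}\Rightarrow w_{i,t+1}$;
- the exit clauses $w_{i,t}\Rightarrow x_i^+$, for those $t$ with $n_1(t)=i$.

There is an exit clause for every $i$, since the meter passes through all of $1,\dots,g(N)$.

Suppose some input satisfies $C$. Give $h^+$ the value of $h$, give $h^-$ the opposite value, and give every $w_{i,t}$ the value of $x_i$. This satisfies all the clauses.

Conversely, a satisfying assignment makes $x_i^-$ or $x_i^+$ true for each $i$. Set $x_i=1$ if $x_i^+$ is true, and $x_i=0$ otherwise. By induction on nodes, $h^+$ is true when $h$ evaluates to 1, and $h^-$ is true when $h$ evaluates to 0. Since $o^-$ is false, $C$ outputs 1. Proposition 2 completes the proof. ∎

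### 5.4. Arbitrary databases

**Proposition 5.** *For each $Q'\subseteq Q$, avoidance of $Q'$ is decidable in polynomial time with an oracle for $\mathrm{SAT}[g]$.*

*Proof.* Let $D$ have $N$ facts. By Proposition 2 we may assume that the given element $a$ is proper, and we must decide whether $\Phi=\Phi(D,a,Q')$ is satisfiable.

A **start** is a variable which plays the part of $s$ in some start clause. Once the values of all starts are fixed, $\Phi$ becomes a Horn formula. For a start $s$, let $W(s)$ be the set of variables reachable from $s$ along step clauses, including $s$. Call $s$ **live** if some member of $W(s)$ is the premise of an exit clause. These notions are computable in polynomial time.

*Starts which are not live can be fixed in advance.* Let $s$ be such a start. If $\Phi$ contains a unit $\neg w$ with $w\in W(s)$, then $s$ is false in every satisfying assignment, and we set it false.

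Otherwise, consider the clauses in which a member of $W(s)$ occurs negatively. They are not units or exit clauses, by assumption. They are not rule clauses, since members of $W(s)$ are tagged with states, while premises of rules are tagged $\mathit{var}$. So they are step clauses, and their conclusions also lie in $W(s)$. Hence a satisfying assignment remains satisfying when all of $W(s)$ is made true. We may do this for all such $s$ at once, and so we set these starts true.

*There are at most $g(N)$ live starts.* The relation Link is a partial injection, because $\mathsf{succ}^D$ and $\mathsf{pred}^D$ are partial functions. Its range omits $0$, because tags are unique. Put $\bar 0=0$, and let $\overline{n+1}$ be the Link-successor of $\bar n$, when there is one. Whenever $\bar n$ is defined, we have:

$$\begin{aligned}\mathrm{Link}(\bar n,y)&\ \text{ implies }\ y=\overline{n+1};\\ \bar n=0&\ \text{ implies }\ n=0;\\ \mathrm{Link}(y,\bar n)&\ \text{ implies }\ n>0\text{ and }y=\overline{n-1}.\end{aligned}\tag{2}$$

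Let $s$ be live, and take a shortest path $s=w_0,w_1,\dots,w_T$ of step clauses from $s$ to the premise of an exit clause. Its members are distinct and each has a $V$-block, so $T<N$. We claim that, for $t\le T$,

$$\mathsf{org}\,w_t=s,\qquad w_t:\ell_t,\qquad r_jw_t=\overline{n_j(t)}\quad\text{for all }j.$$

For $t=0$ this is the start pattern. Suppose it holds for some $t<T$. By uniqueness of tags, the clause $w_t\Rightarrow w_{t+1}$ comes from a pattern for the state $\ell_t$. By (2), that pattern is the one for the branch which the machine actually takes, and it updates the counter correctly. It also preserves the origin and the other counters. This proves the claim.

The exit pattern at $w_T$, together with (2), now gives

$$s=\mathsf{name}\,\overline{n_1(T)},\qquad 1\le n_1(T)\le g(N).$$

Since $\mathsf{name}^D$ is a partial function, there are at most $g(N)$ possibilities for $s$.

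Finally, Horn satisfiability is in P. So we can construct in polynomial time a circuit $C$ which takes values for the live starts as its inputs, and tests whether the remaining Horn formula is satisfiable. We ask the oracle about $(C,1^N)$. If there are no live starts, we run the test directly.³ ∎

**Theorem 6.** *From a counter machine with meter function $g$ we can compute a conjunctive query $q$, without constants and over binary relations, such that:*

1. *the complement of $\mathrm{SAT}[g]$ is polynomial-time many-one reducible to $\mathrm{CERTAINTY}(q)$;*
2. *$\mathrm{CERTAINTY}(q)$ is polynomial-time Turing reducible to $\mathrm{SAT}[g]$.*

*Proof.* Take $q=q_Q$. For (1), combine Proposition 4 with Proposition 3(1). Instances which are ill-formed or have too many inputs are sent to the one-element database containing every possible fact, in which $q$ is certain. For (2), combine Proposition 5 with Proposition 3(2). ∎

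## 6. The Failure of Dichotomy

### 6.1. A concrete example

Under a standard hypothesis, a very simple machine suffices. The Exponential Time Hypothesis (Impagliazzo and Paturi, 2001) implies that 3-SAT with $n$ variables cannot be solved in time $2^{o(n)}$.

**Proposition 7.** *There is a conjunctive query $q$ such that $\mathrm{CERTAINTY}(q)$ is decidable in time $N^{O(\log N)}$, and is neither in P nor coNP-hard if the Exponential Time Hypothesis holds.*

*Proof.* Take a machine which puts 1 in a work counter and then, in round $j=1,2,\dots$, doubles that counter and adds $j$ to the meter. Round $j$ takes $\Theta(2^j)$ steps, so $g(N)=\Theta(\log^2N)$.

The upper bound follows from Theorem 6(2) by exhaustive search. If the problem were coNP-hard, 3-SAT would be solvable in quasi-polynomial time. If it were in P, then Theorem 6(1), with $N=2^{O(\sqrt n)}$, would solve 3-SAT in time $2^{O(\sqrt n)}$. ∎

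### 6.2. The weakest possible hypothesis

To assume only $\mathrm{P}\ne\mathrm{NP}$, we use Ladner's method of delayed diagonalization. It rests on two extreme cases:

- if $g$ is bounded, then $\mathrm{SAT}[g]$ is in P;
- if $g(N)\ge N/2-c$ for some constant $c$, then $\mathrm{SAT}[g]$ is NP-complete, by padding.

**Theorem 8.** *There is a conjunctive query $q$, without constants and over binary relations, such that if $\mathrm{P}\ne\mathrm{NP}$ then $\mathrm{CERTAINTY}(q)$ is neither in P nor coNP-hard under polynomial-time Turing reductions.*

*Proof.* Let $T_0,T_1,\dots$ be an effective list of the clocked polynomial-time oracle machines. Consider the requirements

- $A_j$: with the empty oracle, $T_j$ fails to decide $\mathrm{SAT}[g]$;
- $B_j$: with oracle $\mathrm{SAT}[g]$, $T_j$ fails to decide circuit satisfiability.

Given the code of a counter machine, we can compute its function $g$ and decide $\mathrm{SAT}[g]$. So there are procedures which, given that code and $j$, search for an input witnessing $A_j$ or $B_j$, and terminate exactly when there is one.

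Implement these procedures on work counters. To execute a procedure **with the meter running** is to insert an increment of the meter after each of its instructions. Our machine first obtains its own code.⁴ Then, for $j=0,1,2,\dots$, it does the following:

- (a) with the meter running, it searches for a witness to $A_j$;
- (b) with the meter stopped, it searches for a witness to $B_j$.

Suppose a search of type (a) never ends. Then $g(N)\ge N/2-c$ for some $c$, so $\mathrm{SAT}[g]$ is NP-complete. But $A_j$ fails, so $T_j$ decides it, and $\mathrm{P}=\mathrm{NP}$.

Suppose a search of type (b) never ends. Then $g$ is bounded, so $\mathrm{SAT}[g]$ is in P. But $B_j$ fails, so $T_j$ reduces circuit satisfiability to it, and again $\mathrm{P}=\mathrm{NP}$.

Hence if $\mathrm{P}\ne\mathrm{NP}$, every requirement is met, and $\mathrm{SAT}[g]$ is neither in P nor NP-hard under Turing reductions. Theorem 6 transfers both conclusions to $\mathrm{CERTAINTY}(q)$. ∎

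If $\mathrm{P}=\mathrm{NP}$, then every $\mathrm{CERTAINTY}(q)$ is in P and the conjecture holds trivially. So the hypothesis cannot be weakened.

### 6.3. Recognizing the tractable queries

**Proposition 9.** *Assume $\mathrm{P}\ne\mathrm{NP}$. The set of conjunctive queries $q$ with $\mathrm{CERTAINTY}(q)$ in P is $\Sigma^0_2$-complete. So is the set of those with $\mathrm{CERTAINTY}(q)$ coNP-hard, under either many-one or Turing reductions.*

*Proof.* Each property says that some clocked machine is correct on all inputs. Since $\mathrm{CERTAINTY}(q)$ is decidable uniformly in $q$, this is a $\Sigma^0_2$ condition.

For hardness, we reduce from the $\Sigma^0_2$-complete problem of whether a given recursively enumerable set $E$ is finite. Replace (b), in the proof of Theorem 8, by: with the meter stopped, wait until $j$ elements of $E$ have been enumerated. Every search of type (a) still ends. If $E$ is finite, then $g$ is bounded and $\mathrm{SAT}[g]$ is in P. If $E$ is infinite, then every $A_j$ is met and $\mathrm{SAT}[g]$ is not in P.

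Alternatively, keep (b), and replace (a) by the same wait with the meter running. If $E$ is finite, then $\mathrm{SAT}[g]$ is NP-complete. If $E$ is infinite, then every $B_j$ is met, and it is not NP-hard even under Turing reductions. In both constructions, apply Theorem 6. ∎

## 7. First-Order Rewritings

A **consistent first-order rewriting** of $q$ is a first-order sentence which defines $\mathrm{CERTAINTY}(q)$. To obtain one, we need all wires to be short, including those which do not begin at an initial configuration. This suggests the following problem.⁵

Consider deterministic Turing machines with a two-way infinite tape. A configuration may have any state and any infinite tape contents. A machine is **mortal** if it halts from every configuration. Hooper (1966) proved that mortality is undecidable.

A mortal machine has a uniform bound on the length of its runs. Indeed, with the tape indexed relative to the head, the configurations form a compact space. Those which survive for $n$ steps form a decreasing sequence of closed sets, with empty intersection, so one of these sets is empty.

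**Theorem 10.** *It is undecidable whether a conjunctive query, without constants and over binary relations, has a consistent first-order rewriting.*

*Proof.* Take a Turing machine with at least one instruction. The tags are the tape symbols $\sigma$, and the pairs $(\ell,\sigma)$ of a state and a symbol. For each instruction "in state $\ell$ reading $\sigma$, write $\sigma'$, move right and enter $\ell'$", and each symbol $\rho$, take the pattern

$$\begin{gathered}\mathsf{next}\,w=w',\quad w:(\ell,\sigma),\quad w':(\ell',\rho),\quad \mathrm{true}(w),\quad\mathrm{false}(w'),\\ \mathsf R\,w:\rho,\quad \mathsf{pop}\,\mathsf R\,w=\mathsf R\,w',\quad \mathsf L\,w':\sigma',\quad \mathsf{pop}\,\mathsf L\,w'=\mathsf L\,w .\end{gathered}$$

For a move to the left, exchange $\mathsf L$ and $\mathsf R$. Let $Q$ be the set of these patterns. We show that $q_Q$ has a rewriting if and only if the machine is mortal.

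*Suppose the machine is mortal*, with bound $B$. Fix $Q'\subseteq Q$, a database $D$ and a proper element $a$. For any element $x$, define an infinite word $[x]$ as follows. Its letter in position $n\geq 0$ is the symbol tagging $\mathsf{pop}^n x$ if there is one, and is blank otherwise. Thus

$$x:\sigma\ \text{ and }\ \mathsf{pop}\,x=y\quad\text{imply}\quad[x]=\sigma[y].$$

To an element $w$ tagged $(\ell,\sigma)$, with $\mathsf L\,w$ and $\mathsf R\,w$ defined, assign the configuration with state $\ell$, scanned symbol $\sigma$, and half-tapes $[\mathsf L\,w]$ and $[\mathsf R\,w]$, read outwards from the head. Every clause $w\Rightarrow w'$ of $\Phi(D,a,Q')$ then leads from a configuration to its successor. So every chain of these implications has length at most $B$.

The formula $\Phi(D,a,Q')$ consists of units and such implications. It is therefore unsatisfiable exactly when a chain of length at most $B$ leads from a positive unit to a negative one. This is a first-order condition on $D$ and $a$. By Proposition 2, avoidance of $Q'$ is first-order definable, and Proposition 3(2) gives a rewriting of $q_Q$.

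*Suppose the machine has an infinite run.* For $u=u_0\cdots u_{n-1}\in\{0,1\}^n$ with $n\ge1$, we build a database $D_u$. It has a proper element $a$, and one element for each word which is a half-tape of the run at some time $t\le n$. A word is tagged by its first letter, and $\mathsf{pop}$ sends it to its tail if the tail is present.

For $t\le n$ and $b\in\{0,1\}$, add an element $w_{t,b}$ with site $a$. Its tag and its values under $\mathsf L$ and $\mathsf R$ describe the configuration at time $t$. For $t<n$, put

$$\mathsf{next}\,w_{t,b}=w_{t+1,\;b\oplus u_t}.$$

Each $w_{t,b}$ has both $V$-values, except that $w_{0,0}$ has only $1$ and $w_{n,1}$ has only $0$.

The clauses are the units $w_{0,0}$ and $\neg w_{n,1}$, and all the implications $w\Rightarrow\mathsf{next}\,w$. By Propositions 2 and 3(1), $D_u^+$ is in $\mathrm{CERTAINTY}(q_Q)$ exactly when $u$ has an odd number of ones.

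The domain of $D_u^+$ has size $O(n)$ and depends only on $n$. The presence of each fact depends on at most one bit of $u$. A rewriting would therefore give circuits of constant depth and polynomial size for parity, and there are none (Ajtai, 1983; Furst et al., 1984). ∎

## 8. Further Directions

### 8.1. A fixed schema

The number of relation names in our queries grows with the machine. This can be avoided.

**Proposition 11.** *Theorems 6, 8 and 10 and Propositions 7 and 9 hold for queries over one fixed schema of seven binary relations.*

*Proof.* Let $f_0,\dots,f_p$ be the function symbols of $q$. Form $\hat q$ by replacing each $f_i\,x$ with the term $\mathsf{head}\;\mathsf{tail}^i\,\mathsf{rec}\,x$. This uses three doubled symbols together with $V$.

In any database for $\hat q$, these terms define partial functions by first-order formulas. By Proposition 1, this gives a first-order reduction of $\mathrm{CERTAINTY}(\hat q)$ to $\mathrm{CERTAINTY}(q)$.

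Conversely, given a database $D$ for $q$, keep its $V$-facts and give each of its elements $x$ a list of new elements $x_0,\dots,x_p$. Put $\mathsf{rec}\,x=x_0$ and $\mathsf{tail}\,x_i=x_{i+1}$ for $i<p$, and put $\mathsf{head}\,x_i=f_i^D(x)$ where this is defined. The terms then define exactly the functions $f_i^D$, so this is a polynomial-time reduction in the other direction. Applied to the databases $D_u^+$, it still gives a domain of size $O(n)$, with each fact depending on at most one bit of $u$. ∎

We do not know the least number of binary relations for which dichotomy fails.

### 8.2. Which degrees occur?

Theorem 6 realizes problems of limited nondeterminism, but not every problem in coNP. There is a natural constraint. A falsifying repair can be found by shrinking one block at a time, so for each of these problems search reduces to decision. It would be interesting to characterize the degrees which occur, and in particular to know whether that of graph isomorphism is among them.

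### 8.3. Where dichotomy may survive

Our queries use cycles throughout: in doubling, in Link, and in the rotation of section 4. They are far from the paths and rooted trees for which a dichotomy is known. The question is now to find the widest natural class of queries with self-joins for which one holds. Proposition 9 and Theorem 10 show that an effective classification must confine itself to some such class.

## Notes

1. Doubling an atom is not new. Koutris and Wijsen (2017) use it, for queries without self-joins, to simulate relations which are declared to be consistent. Here it gives a promise of functionality for symbols which are then used many times in one query.

2. Adding dummy witnesses in order to simulate a disjunction by a conjunction is a familiar device; compare Gottlob and Papadimitriou (2003). The purpose of the functional cycle is to obtain the converse reduction, for arbitrary inputs.

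3. After the other starts have been fixed, the live starts form a backdoor to Horn satisfiability, in the sense of Williams et al. (2003).

4. This is Kleene's construction. For a program $P$ and a number $d$, let $P[d]$ load $d$ into a work counter and then run $P$. Let $P$ be the program which, finding there the code $d$ of a program $P'$, computes the code of $P'[d]$ and passes it to the main loop. If $e$ is the code of $P$, then $P[e]$ runs the main loop with its own code.

5. The use of mortality to control arbitrary databases goes back to the work of Hillebrand et al. (1995) on boundedness in Datalog.
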